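\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbM}{\mathbb M}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\title[Martin boundaries of hyperbolic random networks]{Martin Boundaries of Poisson--Delaunay Graphs and Random Networks in Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

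\begin{document}

\begin{abstract}
We classify the positive harmonic functions of simple random walk on the Poisson--Delaunay graph of hyperbolic space $\bbH^d$. In every dimension $d\ge2$ and at every intensity, the Martin boundary is almost surely the sphere at infinity. All of its points are minimal, the Martin kernel is H\"older continuous on it, and the Dirichlet problem at infinity is solvable. The same holds in every simply connected manifold of pinched negative curvature.

We prove the corresponding result on one-ended hyperbolic groups for i.i.d.\ positive conductances with an arbitrary law, and for Bernoulli percolation with parameter close to one. An example shows that invariance, ergodicity and high density do not suffice. The proofs rest on a deterministic extension of Ancona's theorem which requires neither bounded degrees, uniform ellipticity, nor a spectral gap for the network.
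\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central problem in the potential theory of Markov chains is to describe all positive harmonic functions of a given chain, that is, to identify its Martin boundary. In negative curvature there is a classical answer. Anderson and Schoen \cite{AS} showed that the Martin boundary of a simply connected manifold of pinched negative curvature is its sphere at infinity. Ancona \cite{A87,A88} extended this to uniformly elliptic, bounded range random walks with spectral radius less than one on Gromov hyperbolic graphs of bounded degree.

The standard random discretizations of these spaces violate the hypotheses of Ancona's theorem. The Delaunay graph of a Poisson process in $\bbH^d$ has unbounded degrees, arbitrarily long edges, and arbitrarily large pieces which look Euclidean. It is not Gromov hyperbolic and its spectral radius is one. Percolation clusters in a hyperbolic group contain arbitrarily large traps and holes.

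For these models, ergodic theory gives good control of the walk along typical directions. The Martin boundary requires control of all directions in a fixed realization of the environment. The number of directions which can be distinguished at distance $n$ is exponential in $n$, so some of them see very atypical environments. Exceptional directions do occur in related problems. For example, first-passage percolation on a one-ended hyperbolic group has random directions which carry several disjoint geodesic rays \cite{BM}.

We show that positive harmonic functions have no exceptional directions. Almost surely, each point at infinity carries exactly one Martin kernel, and this kernel is minimal. This holds for the Poisson--Delaunay graph in all dimensions and at all intensities. On a one-ended hyperbolic group it holds for i.i.d.\ positive conductances with no moment assumption, and for percolation near $p=1$.

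\subsection{Connections to earlier work}

Ancona's theorem has been extended in several directions. H\"older continuity of the Martin kernel on hyperbolic groups is proved in \cite{INO}. Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{G14} reached the spectral radius, and \cite{G15} treats jumps with superexponential tails. Gekhtman, Gerasimov, Potyagailo and Yang \cite{GGPY} proved a version of Ancona's inequality for the Floyd metric, and Liu and Yang \cite{LY} proved versions along generic rays. These works concern walks which are invariant under a group, and invariance supplies a uniform Harnack inequality and spectral gap.

In the plane, Angel, Barlow, Gurel-Gurevich and Nachmias \cite{ABGN} identified the Martin boundary of a transient one-ended triangulation of bounded degree with the boundary circle of its circle packing; see also \cite{HP}. Benjamini, Paquette and Pfeffer \cite{BPP} asked whether this theory extends to the Poisson--Delaunay graph of $\bbH^2$. Angel, Hutchcroft, Nachmias and Ray \cite{AHNR} identified the Poisson boundary of a class of unimodular triangulations containing this graph, and left the Martin boundary open. We determine the Martin boundary of this graph, in terms of its own embedding. We do not treat general unimodular triangulations. The methods of \cite{ABGN,AHNR,HP} are planar, whereas ours is the same in every dimension.

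For $d\ge3$, previous results describe typical trajectories. Positive speed on the Poisson--Delaunay graph is proved in \cite{P,BKP}, and its low intensity asymptotics in \cite{CLP}. Sakamoto \cite{S2} recently showed that the harmonic measure is singular. For percolation clusters, positive speed goes back to Benjamini, Lyons and Schramm \cite{BLS}. Drift, entropy and dimension on clusters of hyperbolic groups are studied in \cite{S1}. We know of no earlier identification of the Martin boundary for the Poisson--Delaunay graph with $d\ge3$, or for percolation clusters or degenerate i.i.d.\ conductances on a general one-ended hyperbolic group.

\subsection{Methods and main ideas}

We compare the network with a fixed hyperbolic graph $X$ through a function $\rho$ on $X$, called a gauge, which records the scale of the local distortion. The gauge may grow linearly, with small slope. We ask that it be bounded at half of the sites of every long geodesic from the origin. In the random models this follows from a covering argument. Everything else is deterministic.

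The spectral gap of $X$ gives the network a Hardy inequality with weight $e^{-A\rho}$. Fix a site $a$ at which $\rho$ is bounded. At distance $k$ from $a$, an edge subtends an angle which is much smaller than the Hardy weight. The method of exponential weights of Agmon \cite{Ag} and Davies \cite{Da} then shows that paths which turn around $a$ while staying at distance $k$ have doubly exponentially small weight. This outweighs the cost of rerouting them through $a$, and Ancona's inequality at $a$ follows.

Deducing Ancona's inequality from superexponential decay around a ball is an idea of \cite{GL,G14}, and measuring the turning of a path in a metric of Floyd type is as in \cite{GGPY}. The induction in \cite{GL,G14} uses estimates at many points of a geodesic. We instead cut each path at the successive minima of its distance to $a$, so that only the gauge at $a$ matters.

\subsection{Organization}

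Section \ref{sec:notation} fixes notation, and Section \ref{sec:results} introduces the models and states the results. Section \ref{sec:green} proves Ancona's inequality, and Section \ref{sec:martin} identifies the boundary. Gauges for the random models are constructed in Section \ref{sec:random}. Section \ref{sec:example} contains the counterexample. Two elementary lemmas are proved in Appendix \ref{app}.

\section{Notation and setting}\label{sec:notation}

\subsection{The reference graph}

Throughout, $X$ is an infinite connected graph with a base point $o$. Its vertices are called \emph{sites}. We write $d$ for the graph distance, $|z|=d(o,z)$, $B(z,r)$ for the closed ball, and
\[
(z|z')_a=\tfrac12\bigl(d(a,z)+d(a,z')-d(z,z')\bigr)
\]
for the Gromov product. The following is a standing assumption.

\begin{condition}\label{cond:X}
The degrees of $X$ are at most $\Delta$. There is $\tau\ge1$ such that
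\begin{equation}\label{eq:hyp}
(z|z'')_a\ge\min\{(z|z')_a,(z'|z'')_a\}-\tau\qquad\text{for all sites }a,z,z',z''.
\end{equation}
There is $\lambda_0>0$ such that every finitely supported $F:X\to\bbR$ satisfies
\begin{equation}\label{eq:gap}
\lambda_0\sum_zF(z)^2\le\sum_{\{z,z'\}:\,z\sim z'}\bigl(F(z)-F(z')\bigr)^2.
\end{equation}
\end{condition}

In other words, $X$ has bounded degree and is hyperbolic and nonamenable. Cayley graphs of non-elementary hyperbolic groups are examples. Put $b=\log(\Delta+1)\ge1$, so that $|B(z,r)|\le e^{br}$ for all $r\ge0$.

We use some standard facts from \cite{GH,V}. There is $\alpha=\alpha(\tau)>0$ such that for each site $a$ there is a symmetric function $\theta_a$ on $X\times X$ which satisfies the triangle inequality and
\begin{equation}\label{eq:theta}
\tfrac12e^{-\alpha(z|z')_a}\le\theta_a(z,z')\le e^{-\alpha(z|z')_a}.
\end{equation}
It measures the angle between $z$ and $z'$ seen from $a$, and does not vanish on the diagonal.

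Each point $\xi$ of the Gromov boundary $\partial X$ is the endpoint of a geodesic ray $\gamma$ from $o$. Given the ray, define the monotone limit
\begin{equation}\label{eq:ell}
\ell(z)=\lim_{n\to\infty}(z|\gamma(n))_o\le|z|.
\end{equation}
This function is $1$-Lipschitz, $\ell(\gamma(n))=n$, and $z_i\to\xi$ if and only if $\ell(z_i)\to\infty$. Let $(\xi|\eta)_o$ be the infimum of $\liminf_{i,j}(z_i|z_j')_o$ over sequences converging to $\xi$ and $\eta$. Then
\begin{equation}\label{eq:ell-limit}
(\xi|\eta)_o\le\liminf_{z\to\eta}\ell(z)\le\limsup_{z\to\eta}\ell(z)\le(\xi|\eta)_o+2\tau.
\end{equation}
A function $f$ on $\partial X$ is H\"older if $|f(\xi)-f(\eta)|\le Ce^{-c(\xi|\eta)_o}$ for some $C,c>0$. When $X$ is quasi-isometric to $\bbH^d$, this is the usual notion on the round sphere.

\subsection{Networks}

A \emph{network} is an infinite, connected, locally finite graph with vertex set $V$ and positive symmetric conductances $c(x,y)$ on its edges. Put $m(x)=\sum_yc(x,y)$. The random walk steps from $x$ to $y$ with probability $c(x,y)/m(x)$, and $P_x$ is its law when started at $x$. The Dirichlet form is
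\[
\cE(f,g)=\sum_{\{x,y\}:\,x\sim y}c(x,y)\bigl(f(x)-f(y)\bigr)\bigl(g(x)-g(y)\bigr),\qquad\cE(f)=\cE(f,f).
\]

Give a path $(x_0,\dots,x_n)$ the weight $\prod_{i<n}c(x_i,x_{i+1})/\prod_{i\le n}m(x_i)$. The concatenation of two paths at $u$ has weight $m(u)$ times the product of their weights. For $D\subset V$, the Green function $G_D(x,y)$ is the total weight of the paths from $x$ to $y$ in $D$. We write $G=G_V$. These functions are symmetric, and $G_D(x,y)m(y)$ is the mean number of visits to $y$ before the walk from $x$ leaves $D$. If $D$ is finite and $f$ vanishes off $D$, then
\begin{equation}\label{eq:reproduce}
\cE(G_D(\cdot,y),f)=f(y).
\end{equation}
For a transient network, the strong Markov property gives
\begin{equation}\label{eq:markov}
G(x,u)=P_x(\text{hit }u)\,G(u,u),\qquad G(x,y)\ge P_x(\text{hit }u)\,G(u,y).
\end{equation}

A \emph{network over $X$} is a network with a map $\pi:V\to X$ whose fibers are finite. We say that $x$ is \emph{located} at $\pi(x)$. Functions of sites are evaluated at vertices through $\pi$. For instance, $d(a,x)=d(a,\pi(x))$. We compactify $V$ by declaring that $x_i\to\xi\in\partial X$ when $\pi(x_i)\to\xi$.

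\section{Models and main results}\label{sec:results}

\subsection{The Martin boundary}

Fix a transient network and a vertex $x_0$. The Martin kernel is
\[
K(x,y)=G(x,y)/G(x_0,y).
\]
By \eqref{eq:markov}, it is bounded in $y$ for each $x$. The Martin boundary is the set of pointwise limits of $K(\cdot,y)$ as $y$ leaves every finite set. A positive harmonic function $h$ is \emph{minimal} if every harmonic function between $0$ and $h$ is a multiple of $h$.

We will use the Martin representation theorem \cite[Section 24]{W}. It states that every minimal harmonic function with $h(x_0)=1$ belongs to the Martin boundary, and that every positive harmonic function is the integral of these functions against a unique finite measure.

\begin{definition}\label{def:regular}
A network over $X$ is \emph{boundary regular} if it is transient, every point of $\partial X$ is a limit of vertices, and the following hold.
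\begin{enumerate}[label={\rm(\alph*)}]
\item (Continuity) For each $x$, the function $K(x,\cdot)$ extends continuously to $V\cup\partial X$, and is H\"older on $\partial X$.
\item (Minimality) The functions $K(\cdot,\xi)$, $\xi\in\partial X$, are distinct minimal harmonic functions. Moreover, $K(x,\xi)\to0$ as $x\to\eta\in\partial X\setminus\{\xi\}$.
\item (Dirichlet problem) For each $x$, the function $G(x,\cdot)$ vanishes at infinity. Every continuous function on $\partial X$ has a unique continuous extension to $V\cup\partial X$ which is harmonic on $V$.
\end{enumerate}
\end{definition}

The definition does not depend on $x_0$. Parts (a) and (b) imply that the Martin compactification is $V\cup\partial X$. Hence $\nu\mapsto\int K(\cdot,\xi)\,\nu(d\xi)$ is a bijection from the finite measures on $\partial X$ onto the nonnegative harmonic functions.

\subsection{Poisson--Delaunay graphs}

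Let $\bbM$ be a complete simply connected Riemannian manifold of dimension at least two, with sectional curvatures between two negative constants. The main example is $\bbH^d$. Let $\Pi$ be a Poisson process on $\bbM$ with intensity $\lambda\vol$. The Voronoi cell of $x\in\Pi$ is the closed set of points for which $x$ is a nearest point of $\Pi$. The \emph{Delaunay graph} has vertex set $\Pi$, with an edge of unit conductance between any two points whose cells intersect.

As reference graph $X$, take a maximal $1$-separated subset of $\bbM$, and join two of its points if their distance is at most $3$. Locate each $x\in\Pi$ at a nearest site. The graph $X$ has bounded degree and is quasi-isometric to $\bbM$, so it is hyperbolic and $\partial X$ is the sphere at infinity of $\bbM$. It is nonamenable because $\bbM$ has a positive Cheeger constant, and this property passes to nets in manifolds of bounded geometry \cite{K}.

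\begin{theorem}\label{thm:PD}
For every $\lambda>0$, the Delaunay graph of $\Pi$ is almost surely boundary regular. In particular, for all $d\ge2$, the Martin boundary of the Poisson--Delaunay graph of $\bbH^d$ is almost surely the sphere $\partial\bbH^d$, and all of its points are minimal.
\end{theorem}

\subsection{Random conductances and percolation}

Now let $X$ be a Cayley graph of a one-ended hyperbolic group, with random conductances $c_e\in[0,\infty)$ on its edges. A \emph{cluster} is a component of the subgraph of edges with $c_e>0$. An infinite cluster is a network over $X$, with $\pi$ the inclusion.

\begin{theorem}\label{thm:RC}
There is $q=q(X)\in(0,1)$ with the following property. Suppose that, for some $M\ge1$ and every finite set $F$ of edges,
\begin{equation}\label{eq:peierls}
\bbP\bigl(c_e\notin[1/M,M]\text{ for all }e\in F\bigr)\le q^{|F|}.
\end{equation}
Then almost surely there is a unique infinite cluster, and it is boundary regular.
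\end{theorem}

Since $q$ does not depend on $M$, we may take $M$ large and obtain the following.

\begin{corollary}\label{cor:iid}
The conclusion of Theorem \ref{thm:RC} holds for i.i.d.\ conductances with $\bbP(c_e=0)<q$. In particular, it holds for i.i.d.\ conductances with any law on $(0,\infty)$, and for Bernoulli bond percolation with $p>1-q$.
\end{corollary}

\begin{remark}
Our result for percolation is perturbative. We do not know whether it holds for every $p$ above the uniqueness threshold. Theorem \ref{thm:PD} and the case of positive conductances involve no small parameter.
\end{remark}

The next result shows that \eqref{eq:peierls} cannot be replaced by a bound on single edges together with ergodicity.

\begin{proposition}\label{prop:example}
There is a Cayley graph of a one-ended hyperbolic group with the following property. For every $\varepsilon>0$, it carries an invariant ergodic bond percolation in which each edge is open with probability at least $1-\varepsilon$, and whose open subgraph is almost surely connected, spanning, and not boundary regular.
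\end{proposition}

\subsection{A deterministic criterion}

Theorems \ref{thm:PD} and \ref{thm:RC} follow from a statement about a fixed network.

\begin{definition}\label{def:gauge}
A function $\rho:X\to[1,\infty)$ is a \emph{gauge} for a network over $X$ if there is a map $v:X\to V$ such that the following hold at every site $z$.
\begin{enumerate}[label={\rm(G\arabic*)}]
\item\label{G1} We have $\sum_{x\in\pi^{-1}(z)}(1+m(x))\le e^{\rho(z)}$. Every neighbor of a vertex in $\pi^{-1}(z)$ is located in $B(z,\rho(z))$.
\item\label{G2} The vertex $v(z)$ is joined to each vertex of $\pi^{-1}(z)$, and to $v(z')$ for each $z'\sim z$, by a path with at most $e^{\rho(z)}$ edges. All edges of the path have conductance at least $e^{-\rho(z)}$, and all its vertices are located in $B(z,\rho(z))$.
\end{enumerate}
\end{definition}

Both requirements become weaker when $\rho(z)$ increases.

\begin{condition}\label{cond:density}
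There are $R,n_*<\infty$ such that, for every $n\ge n_*$ and every geodesic $\gamma$ of length $n$ from $o$, we have $\rho(\gamma(i))\le R$ for at least $n/2$ of the indices $1\le i\le n$.
\end{condition}

\begin{theorem}\label{thm:criterion}
Let $X$ satisfy Condition \ref{cond:X}. There is $\delta=\delta(X)>0$ such that every network over $X$ which has a $\delta$-Lipschitz gauge satisfying Condition \ref{cond:density} is boundary regular.
\end{theorem}

A constant gauge corresponds to the reversible case of Ancona's theorem. For the applications it is essential that $\delta$ does not depend on $R$.

\section{Estimates on the Green function}\label{sec:green}

Set $A=b+4+\log(16\Delta/\lambda_0+4)$, and fix $\delta>0$ so small that
\begin{equation}\label{eq:delta}
\delta\le\frac18,\qquad\delta\le\frac{\alpha}{8A},\qquad2\Delta\bigl(e^{(b+3)\delta/2}-1\bigr)^2\le\frac{\lambda_0}2.
\end{equation}
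In this section we fix a network over $X$ with a $\delta$-Lipschitz gauge $\rho$. Condition \ref{cond:density} is not needed yet. By \ref{G2},
\[
d(z,v(z))\le\rho(z)\le\rho(o)+|z|/8.
\]
Thus $v$ is finite-to-one, and every point of $\partial X$ is a limit of vertices.

\subsection{A Hardy inequality}

\begin{lemma}\label{lem:hardy}
Every finitely supported $f:V\to\bbR$ satisfies
\begin{equation}\label{eq:hardy}
\sum_xe^{-A\rho(x)}f(x)^2\le\cE(f).
\end{equation}
Consequently, the network is transient, and for every $y\in V$,
\begin{equation}\label{eq:l2}
\sum_xe^{-A\rho(x)}G(x,y)^2\le G(y,y)\le e^{A\rho(y)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F=f\circ v$, which has finite support. Let $\cE_z$ be the contribution to $\cE(f)$ of the edges with both endpoints located in $B(z,\rho(z))$. By \ref{G2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:local}
(f(x)-F(z))^2\le e^{2\rho(z)}\cE_z\qquad\text{if }\pi(x)=z,\text{ or if }x=v(z')\text{ with }z'\sim z.
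\end{equation}
An edge with endpoint $x$ contributes to $\cE_z$ only if $\rho(z)\ge d(z,x)$. Since $\sum_ze^{-(b+1)d(z,x)}\le\sum_{n\ge0}e^{-n}<2$, it follows that
\begin{equation}\label{eq:overlap}
\sum_ze^{-(b+1)\rho(z)}\cE_z\le2\cE(f).
\end{equation}

Put $\psi=e^{-(b+3)\rho/2}$. For adjacent sites $z,z'$,
\[
\bigl(\psi(z)F(z)-\psi(z')F(z')\bigr)^2\le2\psi(z)^2\bigl(F(z)-F(z')\bigr)^2+2\bigl(e^{(b+3)\delta/2}-1\bigr)^2\psi(z')^2F(z')^2.
\]
Apply \eqref{eq:gap} to $\psi F$, and use \eqref{eq:local}, \eqref{eq:overlap} and \eqref{eq:delta}. This gives
\[
\lambda_0\sum\psi^2F^2\le4\Delta\,\cE(f)+\frac{\lambda_0}2\sum\psi^2F^2,
\]
so $\sum\psi^2F^2\le8\Delta\,\cE(f)/\lambda_0$. Since $|\pi^{-1}(z)|\le e^{\rho(z)}$, another use of \eqref{eq:local} and \eqref{eq:overlap} gives
\[
\sum_xe^{-(b+4)\rho(x)}f(x)^2\le\sum_z\psi(z)^2\bigl(2F(z)^2+2e^{2\rho(z)}\cE_z\bigr)\le\Bigl(\frac{16\Delta}{\lambda_0}+4\Bigr)\cE(f).
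\]
As $\rho\ge1$, this proves \eqref{eq:hardy}.

Now take $f=G_D(\cdot,y)$ with $D\ni y$ finite. By \eqref{eq:reproduce}, $\cE(f)=G_D(y,y)$, so the first inequality in \eqref{eq:l2} holds for $G_D$. Keeping only the term $x=y$ gives the second. Let $D$ increase to $V$.
\end{proof}

The next lemma is the usual estimate with exponential weights \cite{Ag,Da}.

\begin{lemma}\label{lem:agmon}
Let $D\subset V$ and $\varphi:V\to\bbR$. Suppose that $|\varphi(x)-\varphi(x')|\le e^{-A\rho(x)}$ for all adjacent $x,x'\in D$. Then for $x,y\in D$,
\[
G_D(x,y)\le2\exp\Bigl\{\frac A2\bigl(\rho(x)+\rho(y)\bigr)+\varphi(y)-\varphi(x)\Bigr\}.
\]
\end{lemma}

\begin{proof}
By exhaustion, we may assume that $D$ is finite. Let $g=G_D(\cdot,y)$ and $f=e^\varphi g$. Expanding the squares gives
\[
\cE(f)-\cE(g,e^{2\varphi}g)=\sum_{\{u,u'\}:\,u\sim u'}2c(u,u')\bigl(\cosh(\varphi(u)-\varphi(u'))-1\bigr)f(u)f(u').
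\]
Only edges inside $D$ contribute. Use $2f(u)f(u')\le f(u)^2+f(u')^2$, the bound $\cosh s-1\le s^2$ for $|s|\le1$, and $m\le e^\rho$. The right side is then at most
\[
\sum_ue^{(1-2A)\rho(u)}f(u)^2\le\tfrac12\cE(f),
\]
by \eqref{eq:hardy}. By \eqref{eq:reproduce}, $\cE(g,e^{2\varphi}g)=e^{\varphi(y)}f(y)$. Hence $\cE(f)\le2e^{\varphi(y)}f(y)$.

The inequality \eqref{eq:hardy} also gives $f(u)\le e^{A\rho(u)/2}\cE(f)^{1/2}$ for every $u$. Taking $u=y$ shows that $\cE(f)^{1/2}\le2e^{\varphi(y)+A\rho(y)/2}$. Taking $u=x$ then proves the lemma.
\end{proof}

\subsection{Detours}

Fix $R\ge1$ and a site $a$ with $\rho(a)\le R$. Write $\theta=\theta_a$, and call $d(a,x)$ the \emph{depth} of $x$. For integers $k\ge1$, put
\[
D_k=\{x\in V:d(a,x)\ge k\},\qquad W_k=\{x\in V:d(a,x)\le2k\}.
\]
Let $k_0\ge R/\delta$ be a large integer, depending only on $X$ and $R$. By the Lipschitz property,
\begin{equation}\label{eq:rho-growth}
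\rho\le2\delta n\quad\text{on }B(a,n),\qquad n\ge k_0.
\end{equation}
If $x$ has depth $n\ge k_0$ and $x'\sim x$, then $(x|x')_a\ge n-d(x,x')\ge3n/4$, by \ref{G1} and \eqref{eq:rho-growth}. Therefore
\begin{equation}\label{eq:edge-angle}
\theta(x,x')\le e^{-3\alpha n/4}.
\end{equation}

We first bound the cost of rerouting a path through $v(a)$.

\begin{lemma}\label{lem:harnack}
For $k\ge k_0$, we have $\sum_{u\in W_k}m(u)\le e^{3bk}$ and
\[
G(x,u)\le\exp(e^{5\delta k})\,G(x,v(a))\qquad\text{for all }u\in W_k,\ x\in V.
\]
\end{lemma}

\begin{proof}
By \ref{G1} and \eqref{eq:rho-growth}, the sum is at most $e^{2bk+4\delta k}\le e^{3bk}$.

Concatenate the paths in \ref{G2} along a geodesic from $a$ to $\pi(u)$, and finish with the path from $v(\pi(u))$ to $u$. The result joins $v(a)$ to $u$ and has at most $(2k+1)e^{4\delta k}$ edges, each of conductance at least $e^{-4\delta k}$. Its vertices have depth at most $3k$, so $m\le e^{6\delta k}$ along it. Hence, if $k_0$ is large,
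\[
P_{v(a)}(\text{hit }u)\ge\exp\bigl(-10\delta k(2k+1)e^{4\delta k}\bigr)\ge\exp(-e^{5\delta k}).
\]
Apply \eqref{eq:markov} and the symmetry of $G$.
\end{proof}

Call $(u,u')$ a \emph{$k$-pair} if $u,u'\in D_k\cap W_k$ and $\theta(u,u')\ge e^{-\alpha k/4}$. A \emph{$k$-detour} is a path in $D_k$ whose endpoints form a $k$-pair. The next two lemmas say that detours have very small weight, and that a path which turns around $a$ at a large distance must contain one.

\begin{lemma}\label{lem:detour-weight}
If $k\ge k_0$ and $(u,u')$ is a $k$-pair, then
\[
G_{D_k}(u,u')\le2\exp\bigl(4A\delta k+1-e^{\alpha k/4}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\varphi=e^{\alpha k/2}\theta(u,\cdot)$. If $x$ has depth $n\ge k$ and $x'\sim x$, then \eqref{eq:edge-angle}, \eqref{eq:delta} and \eqref{eq:rho-growth} give
\[
|\varphi(x)-\varphi(x')|\le e^{-\alpha n/4}\le e^{-2A\delta n}\le e^{-A\rho(x)}.
\]
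So Lemma \ref{lem:agmon} applies on $D_k$. We have $\varphi(u)\le1$ by \eqref{eq:theta}, while $\varphi(u')\ge e^{\alpha k/4}$. Finally, $\rho(u)$ and $\rho(u')$ are at most $4\delta k$.
\end{proof}

\begin{lemma}\label{lem:detour-exists}
Let $k_1\ge k_0$. Let $(y_0,\dots,y_n)$ be a path in $D_{k_1}$, none of whose subpaths is a $k$-detour with $k\ge k_1$. Then
\[
\theta(y_0,y_n)\le4\sum_{k\ge k_1}e^{-\alpha k/4}.
\]
\end{lemma}

\begin{proof}
Let $y_p$ be a vertex of minimal depth. Set $s_0=0$. As long as the depth of $y_{s_i}$ is not minimal, let $s_{i+1}$ be the first time after $s_i$ at which the depth is strictly smaller. The procedure stops at some $s_I\le p$. The depths $k(i)$ of the vertices $y_{s_i}$ are distinct integers, each at least $k_1$.

Fix $i<I$, and write $w=y_{s_{i+1}-1}$. The subpath from $y_{s_i}$ to $w$ lies in $D_{k(i)}$. The vertex $w$ is adjacent to a vertex of depth less than $k(i)$, so $w\in W_{k(i)}$ by \ref{G1} and \eqref{eq:rho-growth}. Since this subpath is not a $k(i)$-detour, $\theta(y_{s_i},w)<e^{-\alpha k(i)/4}$. Applying \eqref{eq:edge-angle} at $w$, we get
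\[
\theta(y_{s_i},y_{s_{i+1}})\le2e^{-\alpha k(i)/4}.
\]
The subpath from $y_{s_I}$ to $y_p$ lies in $D_{k(I)}$ and has both endpoints at depth $k(I)$, so $\theta(y_{s_I},y_p)\le e^{-\alpha k(I)/4}$. Summing gives $\theta(y_0,y_p)\le2\sum_{k\ge k_1}e^{-\alpha k/4}$. The same argument for the reversed path bounds $\theta(y_p,y_n)$.
\end{proof}

\subsection{Ancona's inequality}

\begin{proposition}\label{prop:ancona}
For every $R\ge1$ there is $C=C(X,R)$ such that, if $\rho(a)\le R$ and $x,y\in V$ satisfy $(x|y)_a\le3\tau$, then
\[
C^{-1}G(x,v(a))\,G(v(a),y)\le G(x,y)\le C\,G(x,v(a))\,G(v(a),y).
\]
\end{proposition}

\begin{proof}
We have $\rho(v(a))\le2R$, so the lower bound follows from \eqref{eq:markov} and \eqref{eq:l2}.

For the upper bound, choose $k_1\ge k_0$ with $4\sum_{k\ge k_1}e^{-\alpha k/4}<\frac12e^{-3\alpha\tau}$. By \eqref{eq:theta} and Lemma \ref{lem:detour-exists}, every path from $x$ to $y$ either visits $W_{k_1}$ or contains a $k$-detour for some $k\ge k_1$. Cutting the path at such a visit, or at the endpoints of such a detour, gives
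\begin{align*}
G(x,y)&\le\sum_{u\in W_{k_1}}G(x,u)\,m(u)\,G(u,y)\\
&\qquad+\sum_{k\ge k_1}\ \sum_{k\text{-pairs }(u,u')}G(x,u)\,m(u)\,G_{D_k}(u,u')\,m(u')\,G(u',y).
\end{align*}
By Lemmas \ref{lem:harnack} and \ref{lem:detour-weight}, the right side is at most $G(x,v(a))\,G(v(a),y)$ times
\[
\exp\bigl(3bk_1+2e^{5\delta k_1}\bigr)+2\sum_{k\ge k_1}\exp\bigl(6bk+2e^{5\delta k}+4A\delta k+1-e^{\alpha k/4}\bigr).
\]
The series converges, because $5\delta\le\alpha/8$ by \eqref{eq:delta}.
\end{proof}

\section{Identification of the Martin boundary}\label{sec:martin}

We now prove Theorem \ref{thm:criterion}, with $\delta$ as in \eqref{eq:delta}. Assume Condition \ref{cond:density}.

\subsection{Nested sets along a ray}

Fix $\xi\in\partial X$ and a geodesic ray $\gamma$ from $o$ to $\xi$, and define $\ell$ by \eqref{eq:ell}. Put $L=\lceil2R+7\tau\rceil$. Let $n_1$ be the first index $n\ge1$ with $\rho(\gamma(n))\le R$, and let $n_{j+1}$ be the first such index exceeding $n_j+L$. Every such index lies in an interval $[n_j,n_j+L]$, so Condition \ref{cond:density} gives
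\begin{equation}\label{eq:nj}
j\le n_j\le(2L+2)j+n_*.
\end{equation}
Set
\[
v_j=v(\gamma(n_j)),\qquad O_j=\{x\in V:\ell(x)<n_j-\tau\}.
\]
The sets $O_j$ increase to $V$.

\begin{lemma}\label{lem:nested}
There is $C=C(X,R)\ge1$ such that the following hold for all $j$.
\begin{enumerate}[label={\rm(\alph*)}]
\item\label{n:ancona} If $x\in O_j$ and $y\notin O_{j+1}$, then $C^{-1}\le\dfrac{G(x,y)}{G(x,v_j)G(v_j,y)}\le C$.
\item\label{n:l2} $G(v_j,v_j)\le C$, and $\sum_iG(x,v_i)^2\le C\,G(x,x)$ for all $x\in V$.
\item\label{n:geometry} $v_j\in O_{j+1}$ and $v_{j+1}\notin O_j$. Every neighbor of a vertex of $O_j$ lies in $O_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=\gamma(n_j)$. By Lemma \ref{lem:products}(a), we have $(x|y)_a\le3\tau$ whenever $x\in O_j$ and $\ell(y)\ge n_j$. So \ref{n:ancona} follows from Proposition \ref{prop:ancona}.

Since $d(a,v_j)\le R$, the vertices $v_j$ are distinct, $\rho(v_j)\le2R$, and $|\ell(v_j)-n_j|\le R$. This gives the first part of \ref{n:geometry}. Together with \eqref{eq:l2}, it also gives \ref{n:l2}.

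Finally, let $y\sim x\in O_j$. If $\ell(y)<n_j$, then $y\in O_{j+1}$. Otherwise,
\[
3\tau\ge(x|y)_a\ge d(a,y)-\rho(y)\ge\tfrac12d(a,y)-R.
\]
Then $\ell(y)\le n_j+d(a,y)\le n_j+2R+6\tau<n_{j+1}-\tau$.
\end{proof}

For the rest of this section, $C$ is the constant in Lemma \ref{lem:nested}.

\subsection{Convergence of the Martin kernel}

We follow the scheme of \cite{AS,GL}, in which a common part is repeatedly subtracted from two positive functions. That scheme normally uses Ancona's inequality in subdomains. The next lemma lets us work with the inequality in the whole network.

For a finite positive measure $\mu$ on $V$, write $G\mu=\sum_x\mu(x)G(x,\cdot)$. Let $\cP_j$ be the set of functions $G\mu$ with $\mu\ne0$ supported in $O_j$.

\begin{lemma}\label{lem:peel}
Let $N=\lceil2C^4\rceil+3$ and $\sigma=1/(2C^2)$. If $u\in\cP_j$ and $y'\notin O_{j+N}$, then
\[
u-\sigma\,u(y')\,\frac{G(v_j,\cdot)}{G(v_j,y')}
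\]
agrees on $V\setminus O_{j+N}$ with an element of $\cP_{j+N}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:nested}\ref{n:l2}, there is $i\in[j+2,j+N-2]$ with $G(v_j,v_i)^2\le1/(2C^2)$. Write $u=G\mu$. Start the walk from $\mu$, and stop it when it hits $v_j$ or leaves $O_{i+1}$. Let $\beta$ be the mass stopped at $v_j$, and let $\mu'$ be the distribution of the mass stopped elsewhere. By Lemma \ref{lem:nested}\ref{n:geometry}, $\mu'$ is supported in $O_{i+2}\setminus O_{i+1}$. The strong Markov property gives
\[
u\ge\beta G(v_j,\cdot)+G\mu',\qquad\text{with equality at }v_j\text{ and on }V\setminus O_{i+1}.
\]
We have $v_j\in O_i$ and $v_i\notin O_{j+1}$. Applying Lemma \ref{lem:nested}\ref{n:ancona} with index $i$ and then with index $j$, we get
\[
G\mu'(v_j)\le C\,G(v_j,v_i)\,G\mu'(v_i)\le C\,G(v_j,v_i)\,u(v_i)\le C^2G(v_j,v_i)^2u(v_j)\le\tfrac12u(v_j).
\]
Therefore $\beta G(v_j,v_j)\ge u(v_j)/2$. Using Lemma \ref{lem:nested} once more,
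\[
\beta\ge\frac{u(v_j)}{2C}\ge\frac{\sigma\,u(y')}{G(v_j,y')}=:\beta'.
\]
The required element of $\cP_{j+N}$ is $(\beta-\beta')G(v_j,\cdot)+G\mu'$.
\end{proof}

\begin{proposition}\label{prop:holder}
There is $c>0$ such that for each $x\in V$ there is $C_x<\infty$ with
\[
|K(x,y)-K(x,y')|\le C_xe^{-c\min\{\ell(y),\ell(y')\}}\qquad\text{for all }y,y'\in V.
\]
The constants do not depend on $\xi$ or $\gamma$.
\end{proposition}

\begin{proof}
Fix $j>\max\{|x|,|x_0|\}+\tau$, so that $x,x_0\in O_j$. Let $y,y'\notin O_{j+kN+1}$, and put
\[
u=\frac{G(x,\cdot)}{G(x,y')},\qquad\tilde u=\frac{G(x_0,\cdot)}{G(x_0,y')}.
\]
Apply Lemma \ref{lem:peel} $k$ times to each of these functions. At each step the two functions have the same value at $y'$, so the same function is subtracted from both. We obtain $u_k,\tilde u_k\in\cP_{j+kN}$ with
\[
u(y)-\tilde u(y)=u_k(y)-\tilde u_k(y),\qquad u_k(y')=\tilde u_k(y')=(1-\sigma)^k.
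\]
By Lemma \ref{lem:nested}\ref{n:ancona}, any $g,\tilde g\in\cP_{j+kN}$ satisfy $g(y)/g(y')\le C^4\tilde g(y)/\tilde g(y')$. Taking $\tilde g=\tilde u$ shows that $u_k(y)$ and $\tilde u_k(y)$ both lie between $0$ and $C^4(1-\sigma)^k\tilde u(y)$. Hence
\[
\Bigl|\frac{K(x,y)}{K(x,y')}-1\Bigr|=\Bigl|\frac{u(y)}{\tilde u(y)}-1\Bigr|\le C^4(1-\sigma)^k.
\]
The proposition follows from \eqref{eq:nj} and the boundedness of $K(x,\cdot)$.
\end{proof}

\subsection{Minimality and the Dirichlet problem}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Transience was proved in Lemma \ref{lem:hardy}. By Proposition \ref{prop:holder}, $K(x,y)$ has a limit $K(x,\xi)$ as $y\to\xi$. This holds for every $\xi$, so the extension is continuous. It is H\"older on $\partial X$ by the same proposition and \eqref{eq:ell-limit}. The limits are harmonic because the network is locally finite.

If $x\in O_j$ and $y\notin O_{j+1}$, then Lemma \ref{lem:nested} and \eqref{eq:markov} give $G(x,y)\le C^2G(x,v_j)$. The right side tends to zero as $j\to\infty$, by Lemma \ref{lem:nested}\ref{n:l2}. Thus $G(x,y)\to0$ as $y\to\xi$. By compactness, $G(x,\cdot)$ vanishes at infinity.

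Next let $U$ be a neighborhood of $\xi$ in $\partial X$. By \eqref{eq:ell-limit}, there is $j$ such that every $\eta\in\partial X\setminus U$ is a limit of vertices of $O_j$. For such $\eta$ and for $x\notin O_{j+1}$, Lemma \ref{lem:nested}\ref{n:ancona} gives $K(x,\eta)\le C\,G(x,v_j)K(v_j,\eta)$. Since $K(v_j,\cdot)$ is bounded,
\begin{equation}\label{eq:vanish}
\lim_{x\to\xi}\ \sup_{\eta\in\partial X\setminus U}K(x,\eta)=0.
\end{equation}

To prove distinctness and minimality, consider $f_j(\eta)=G(x_0,v_j)K(v_j,\eta)$. By \eqref{eq:markov}, $f_j\le G(v_j,v_j)\le C$. Since $v_j\to\xi$, \eqref{eq:vanish} shows that $f_j(\eta)\to0$ for each $\eta\ne\xi$. On the other hand, Lemma \ref{lem:nested}\ref{n:ancona} gives $f_j(\xi)\ge1/C$ once $x_0\in O_j$. So $K(\cdot,\xi)\ne K(\cdot,\eta)$ for $\eta\ne\xi$, and the Martin boundary is homeomorphic to $\partial X$.

By the representation theorem, $K(\cdot,\xi)=\int K(\cdot,\eta)\,\nu_\xi(d\eta)$, where $\nu_\xi$ is a finite measure carried by the minimal points. Then $\int f_j\,d\nu_\xi=f_j(\xi)\ge1/C$ for large $j$. Dominated convergence forces $\nu_\xi(\{\xi\})>0$, so $\xi$ is minimal.

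Finally, let $\nu$ be the measure which represents the constant function $1$. For continuous $f$ on $\partial X$, the function $h(x)=\int f(\eta)K(x,\eta)\,\nu(d\eta)$ is harmonic. By \eqref{eq:vanish}, the probability measures $K(x,\eta)\,\nu(d\eta)$ converge weakly to the point mass at $\xi$ as $x\to\xi$. Hence $h(x)\to f(\xi)$. Uniqueness follows from the maximum principle.
\end{proof}

\section{Gauges in random environments}\label{sec:random}

\subsection{A covering lemma}

In the next lemma, $E(z,k)$ stands for the presence of a defect of size $k$ at the site $z$.

\begin{lemma}\label{lem:envelope}
Let $\varepsilon\in(0,1)$, let $\kappa=28(b+2)/\varepsilon$, and let $R\ge1$ be an integer. Let $E(z,k)$ be events indexed by sites $z$ and integers $k\ge R$. Suppose that
\begin{equation}\label{eq:joint}
\bbP\Bigl(\bigcap_iE(z_i,k_i)\Bigr)\le e^{-\kappa\sum_ik_i}
\end{equation}
for every finite family of pairwise disjoint balls $B(z_i,k_i)$. Define
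\[
\rho(a)=\max\Bigl\{R,\ \sup\{k-\varepsilon d(a,z):E(z,k)\text{ occurs}\}\Bigr\}.
\]
Almost surely, $\rho$ is finite, is $\varepsilon$-Lipschitz, and satisfies Condition \ref{cond:density}.
\end{lemma}

\begin{proof}
For $n\ge R$, we have $\bbP(\rho(o)>n)\le\sum_{k>n}e^{bk/\varepsilon-\kappa k}$, which tends to zero. So $\rho(o)$ is almost surely finite. Then $\rho$ is finite and $\varepsilon$-Lipschitz, being a supremum of $\varepsilon$-Lipschitz functions.

Fix a geodesic $\gamma$ of length $n$ from $o$, and suppose that $\rho(\gamma(p))>R$ for more than $n/2$ of the indices $1\le p\le n$. Each of these sites lies in a ball $B(z,k/\varepsilon)$ for which $E(z,k)$ occurs. Choose one ball for each site. By the Vitali covering lemma, there is a disjoint subfamily $B(z_i,k_i/\varepsilon)$ such that the balls $B(z_i,3k_i/\varepsilon)$ cover all these sites. The ball $B(z_i,3k_i/\varepsilon)$ contains at most $7k_i/\varepsilon$ sites of $\gamma$. Therefore $\sum_ik_i\ge\varepsilon n/14$.

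By \eqref{eq:joint}, a given family of this kind occurs with probability at most
\[
e^{-\kappa\varepsilon n/28}\prod_ie^{-\kappa k_i/2}.
\]
Label each of its balls by the least $p\ge1$ such that it contains $\gamma(p)$. The labels are distinct. Given the label and $k_i$, there are at most $e^{bk_i/\varepsilon}$ choices for $z_i$. The sum over all families is thus at most
\[
e^{-(b+2)n}\Bigl(1+\sum_{k\ge1}e^{bk/\varepsilon-\kappa k/2}\Bigr)^n\le2^ne^{-(b+2)n}.
\]
There are at most $e^{bn}$ choices for $\gamma$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{The Poisson--Delaunay graph}

\begin{proof}[Proof of Theorem \ref{thm:PD}]
Write $d_\bbM$ and $B_\bbM$ for the distance and the closed balls of $\bbM$. Every point of $\bbM$ is within distance $1$ of a site. Subdividing a geodesic into pieces of length at most $1$ shows that
\begin{equation}\label{eq:net}
d(z,z')\le d_\bbM(z,z')+1\qquad\text{for all sites }z,z'.
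\end{equation}
By volume comparison, there are $c_0>0$ and $C_0\ge1$ such that every ball of radius $r\ge1$ in $\bbM$ has volume between $c_0e^{c_0r}$ and $e^{C_0r}$.

For an integer $k\ge36C_0$, put $s=k/(12C_0)\ge3$. Let $E(z,k)$ be the event that at least one of the following occurs:
\begin{enumerate}[label={\rm(\roman*)}]
\item $B_\bbM(z,3s)$ contains more than $e^{k/2}$ points of $\Pi$;
\item for some site $z'\in B_\bbM(z,2s+1)$, the ball $B_\bbM(z',s-1)$ contains no point of $\Pi$.
\end{enumerate}
This event depends only on $\Pi\cap B_\bbM(z,3s)$. By \eqref{eq:net} and $3s+2\le k$, every site within distance $1$ of $B_\bbM(z,3s)$ lies in $B(z,k)$. So disjoint balls $B(z_i,k_i)$ correspond to disjoint balls of $\bbM$, and hence to independent events.

The number of points in (i) is Poisson with mean at most $\lambda e^{k/4}$. The exponential Markov inequality and a union bound give
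\[
\bbP(E(z,k))\le\exp\bigl(2\lambda e^{k/4}-e^{k/2}\bigr)+e^{bk}\exp\bigl(-\lambda c_0e^{c_0(s-1)}\bigr).
\]
This decays faster than any exponential in $k$. Thus Lemma \ref{lem:envelope} applies with $\varepsilon=\delta$ and a sufficiently large $R=R(\bbM,\lambda)$. Let $\rho$ be the resulting function, and let $v(z)$ be a point of $\Pi$ nearest to $z$. We claim that $\rho+1$ is a gauge.

Fix $z$, and let $k=\lfloor\rho(z)\rfloor+1$. By the definition of $\rho$, the event $E(z,k)$ does not occur. Hence every point of $B_\bbM(z,2s)$ is within distance $s$ of $\Pi$. Also, the set $Q=\Pi\cap B_\bbM(z,3s)$ has at most $e^{k/2}$ points, all located in $B(z,k)$.

Let $x\in\pi^{-1}(z)$, so that $d_\bbM(x,z)\le1$. The cell of $x$ contains the geodesic from $x$ to each of its points. If it were not contained in $B_\bbM(x,s)$, it would contain a point $w$ with $s<d_\bbM(x,w)\le s+1$. This is impossible, because $w\in B_\bbM(z,2s)$ is within distance $s$ of $\Pi$. Therefore all neighbors of $x$ lie in $B_\bbM(x,2s)$, and so in $Q$. It follows that
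\[
\sum_{x\in\pi^{-1}(z)}(1+m(x))\le|Q|^2\le e^k,
\]
and \ref{G1} holds.

Now let $w$ be either a vertex in $\pi^{-1}(z)$ or a site adjacent to $z$. The geodesic segment from $z$ to $w$ lies in $B_\bbM(z,3)$. Every cell which meets it therefore belongs to a point of $\Pi\cap B_\bbM(z,s+3)\subset Q$. These finitely many closed cells cover a connected set, so their points span a connected subgraph of the Delaunay graph. This subgraph contains $v(z)$ and every point of $\Pi$ nearest to $w$. This proves \ref{G2}.

Properties \ref{G1} and \ref{G2} also show that the graph is locally finite and connected. Theorem \ref{thm:criterion} now applies.
\end{proof}

\subsection{Random conductances}

Let $X$ be a Cayley graph of a one-ended hyperbolic group. Hypothesis \eqref{eq:peierls} gives no control on the size of the exceptional conductances, so the cluster itself need not have a Lipschitz gauge. We will observe the walk only on a set $V^\circ$ which avoids these conductances. Induced networks are used in a similar way in \cite{BLS,Vi}.

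Call a site \emph{bad} if it is an endpoint of an edge with $c_e\notin[1/M,M]$, and \emph{good} otherwise. Choosing one such edge at each site of a finite set $S$ gives at least $|S|/2$ distinct edges. So \eqref{eq:peierls} implies
\begin{equation}\label{eq:bad-sites}
\bbP(\text{all sites of }S\text{ are bad})\le(\Delta\sqrt q)^{|S|}.
\end{equation}

Hyperbolic groups are finitely presented. Hence there is an integer $t\ge1$ such that every cycle in $X$ is a sum modulo $2$ of cycles of length at most $t$. A set is \emph{$t$-connected} if it is connected in the graph which joins sites at distance at most $t$. A \emph{defect} is a maximal $t$-connected set of bad sites. Write $N_t(S)$ for the closed $t$-neighborhood of $S$. If $S$ is a defect, then $N_t(S)$ is connected, and all sites of $N_t(S)\setminus S$ are good.

The \emph{hull} $\widehat S$ of a finite defect $S$ is the union of $S$ and the finite components of $X\setminus S$. Since $X$ is one-ended, $X\setminus\widehat S$ is connected. Put $S^+=\widehat S\cup N_t(S)$. This set is connected and contains all neighbors of $\widehat S$. Applying \eqref{eq:gap} to the indicator of $\widehat S\setminus S$ gives $\lambda_0|\widehat S\setminus S|\le\Delta|S|$. Thus
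\begin{equation}\label{eq:hull}
\diam S^+\le|S^+|\le C_1|S|,\qquad\text{where }C_1=\Delta/\lambda_0+e^{bt}.
\end{equation}
Set $\varepsilon=\delta/(13bC_1)$, and let $\kappa$ be as in Lemma \ref{lem:envelope}. Define $q$ by
\[
e^{1+bt}\Delta\sqrt q=e^{-\kappa t}.
\]
This constant depends only on $X$.

\begin{lemma}\label{lem:defects}
Assume \eqref{eq:peierls}. Almost surely, all defects are finite, and there is an $\varepsilon$-Lipschitz function $\rho\ge1$ satisfying Condition \ref{cond:density} such that
\begin{equation}\label{eq:defect-size}
\diam S^+\le2C_1\rho(a)\qquad\text{for every defect }S\text{ and every }a\in S^+.
\end{equation}
\end{lemma}

\begin{proof}
For $k\ge1$, let $E(z,k)$ be the event that $z$ belongs to a $t$-connected set of $\lceil k/t\rceil$ bad sites. Such a set lies in $B(z,k)$. By the usual bound on connected subgraphs, there are at most $e^{(1+bt)j}$ $t$-connected sets of size $j$ containing $z$. So \eqref{eq:bad-sites} and the choice of $q$ give \eqref{eq:joint}. Let $\rho$ be the function from Lemma \ref{lem:envelope}, with $R=1$.

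If $z$ lies in a defect $S$, then $E(z,tj)$ occurs for every positive integer $j\le|S|$. Hence $|S|\le\rho(z)<\infty$. For $a\in S^+$, \eqref{eq:hull} gives $\rho(a)\ge|S|-\varepsilon C_1|S|\ge|S|/2$. A second use of \eqref{eq:hull} proves \eqref{eq:defect-size}.
\end{proof}

We work on the event in Lemma \ref{lem:defects}. Let $V^\circ$ be the set of sites which lie in no hull. All of its sites are good. By \eqref{eq:defect-size}, each site lies in only finitely many hulls. So each site outside $V^\circ$ lies in a hull which is maximal under inclusion.

\begin{lemma}\label{lem:holes}
The set $V^\circ$ has the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item\label{h:boundary} If $\widehat S$ is a maximal hull, then $S^+\setminus\widehat S\subset V^\circ$.
\item\label{h:reroute} Let $\gamma$ be a path in $X$ between $x,y\in V^\circ$. Then $x$ and $y$ are joined by a path in $V^\circ$ which lies in the union of $\gamma$ and the sets $S^+$, over the defects $S$ that meet $\gamma$.
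\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{h:boundary}, let $S'\ne S$ be another defect. The connected set $N_t(S')$ avoids $S$, so $S'$ lies in one component of $X\setminus S$. If that component is finite, then $X\setminus\widehat S$ is an infinite connected set avoiding $S'$, and so $\widehat{S'}\subset\widehat S$. Otherwise the connected set $S^+$ avoids $S'$. It is then either contained in $\widehat{S'}$ or disjoint from it. The first possibility contradicts maximality, since $S^+$ is strictly larger than $\widehat S$. In all remaining cases, $\widehat{S'}$ does not meet $S^+\setminus\widehat S$.

For \ref{h:reroute}, note that a path cannot enter a hull without visiting its defect. So a path of good sites which starts in $V^\circ$ stays in $V^\circ$. If $\gamma$ contains a bad site, let $S$ be the first defect it meets. Let $x'$ be the site just before its first visit to $S$, and let $y'$ be the site just after its last visit to $S$. Both are outside $\widehat S$, since they are joined to $x$ and $y$, respectively, in $X\setminus S$.

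The sites $x'$ and $y'$ are therefore joined by a path avoiding $S$. They are also joined by a path in $N_t(S)$. By Lemma \ref{lem:timar}, applied to $S$ and $X\setminus N_t(S)$, they are joined by a path in $N_t(S)\setminus S$. This path consists of good sites, so it lies in $V^\circ$. Repeat the argument with the part of $\gamma$ from $y'$ to $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RC}]
Define $v(z)=z$ for $z\in V^\circ$. For $z\notin V^\circ$, take a maximal hull $\widehat S$ containing $z$, and choose $v(z)\in S^+\setminus\widehat S$. Then $v(z)\in V^\circ$, and
\begin{equation}\label{eq:close}
d(z,v(z))\le2C_1\rho(z)\le2C_1\rho(o)+|z|/8.
\end{equation}
So $V^\circ$ is infinite. By Lemma \ref{lem:holes}\ref{h:reroute}, it lies in a single cluster $\cC$. By Lemma \ref{lem:holes}\ref{h:boundary}, every infinite cluster meets $V^\circ$. Thus $\cC$ is the only infinite cluster.

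\smallskip
\emph{Step 1: the induced network.} The walk on $\cC$ leaves each maximal hull almost surely, and it does so at a site of $V^\circ$. For distinct $x,y\in V^\circ$, define
\[
c^\circ(x,y)=m(x)\,P_x(\text{the first visit to }V^\circ\text{ after time }0\text{ is at }y).
\]
By reversibility these conductances are symmetric. They satisfy $c^\circ\ge c$ on $V^\circ$, and their vertex weights satisfy $m^\circ\le m\le\Delta M$. The Green function $G^\circ$ of this network is the restriction of $G$ to $V^\circ\times V^\circ$. Indeed, observing the walk only on $V^\circ$ does not change the number of visits to $y\in V^\circ$. Deleting the steps from $y$ to itself then multiplies the mean number of visits by $m^\circ(y)/m(y)$.

\smallskip
\emph{Step 2: a gauge for the induced network.} The function
\[
\rho^\circ=13bC_1\rho+\log(1+\Delta M)
\]
is $\delta$-Lipschitz and satisfies Condition \ref{cond:density}. We claim that it is a gauge for $(V^\circ,c^\circ)$.

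If $c^\circ(x,y)>0$, then $x$ and $y$ are adjacent in $X$ or lie in a common set $S^+$. So \eqref{eq:defect-size} and $m^\circ\le\Delta M$ give \ref{G1}.

For \ref{G2}, let $z'\sim z$. By \eqref{eq:close} and $\rho(z')\le2\rho(z)$, a geodesic from $v(z)$ to $v(z')$ has length at most $7C_1\rho(z)$, and it lies in $B(z,9C_1\rho(z))$. On this ball, $\rho\le2\rho(z)$. By Lemma \ref{lem:holes}\ref{h:reroute} and \eqref{eq:defect-size}, $v(z)$ and $v(z')$ are joined by a self-avoiding path in $V^\circ\cap B(z,13C_1\rho(z))$. This path has at most $e^{13bC_1\rho(z)}$ edges, each of conductance at least $1/M$. This proves the claim.

By Theorem \ref{thm:criterion}, the induced network is boundary regular.

\smallskip
\emph{Step 3: return to the cluster.} For $x\in\cC$, let $H(x,\cdot)$ be the hitting distribution of $V^\circ$ for the walk from $x$. It is supported within distance $2C_1\rho(x)$ of $x$. By the second inequality in \eqref{eq:close}, if $x\to\xi\in\partial X$, then the whole support of $H(x,\cdot)$ converges to $\xi$.

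Take $x_0\in V^\circ$, and let $K^\circ$ be the Martin kernel of the induced network. If $x,y\in\cC$ do not lie in a common hull, every path between them visits $V^\circ$. Decomposing at the first and last such visits gives
\[
G(x,y)=\sum_{x',y'\in V^\circ}H(x,x')\,H(y,y')\,G^\circ(x',y').
\]
Hence $G(x,\cdot)$ vanishes at infinity. Moreover, $K(x,y)$ is a convex combination of the numbers $\sum_{x'}H(x,x')K^\circ(x',y')$, with $y'$ in the support of $H(y,\cdot)$. Therefore
\[
\lim_{y\to\xi}K(x,y)=\sum_{x'}H(x,x')K^\circ(x',\xi).
\]
This is a finite sum of H\"older functions of $\xi$.

Since hulls are finite, optional stopping shows that $h\mapsto\sum_{x'}H(\cdot,x')h(x')$ is a linear bijection from the harmonic functions on $V^\circ$ to those on $\cC$. Its inverse is restriction. It preserves positivity, and hence minimality. It also preserves limits at points of $\partial X$. All parts of Definition \ref{def:regular} therefore pass from $V^\circ$ to $\cC$.
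\end{proof}

\section{An invariant percolation which is not boundary regular}\label{sec:example}

The example consists of two copies of a graph, joined along a set which a conditioned walk visits only finitely often. Constructions with two sheets are classical in potential theory; see for instance \cite{L}.

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $\mathsf G$ be the group of orientation-preserving isometries of $\bbH^d$, where $d\ge2$. Let $\Gamma<\mathsf G$ be a torsion-free cocompact lattice, and let $X_0$ be a Cayley graph of $\Gamma$. We identify its sites with an orbit in $\bbH^d$. Let $X=X_0\times\{0,1\}$ consist of two copies of $X_0$, with a \emph{rung} joining $(z,0)$ to $(z,1)$ for each $z$. This is a Cayley graph of the one-ended hyperbolic group $\Gamma\times\mathbb Z/2\mathbb Z$, and $\partial X=\partial X_0$.

We may assume that $\varepsilon<1$. Take a nonuniform lattice $\Lambda<\mathsf G$. Let $\mathcal H$ be a nonempty $\Lambda$-invariant union of horoballs whose image occupies less than a fraction $\varepsilon$ of the volume of $\Lambda\backslash\bbH^d$. Sample $g\Lambda$ from the invariant probability measure on $\mathsf G/\Lambda$. Close the rung at $z$ if $z\in g\mathcal H$, and leave all other edges open.

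This percolation is invariant, and each edge is closed with probability less than $\varepsilon$. It is ergodic by Moore's theorem \cite{Mo}, which states that every closed noncompact subgroup of $\mathsf G$ acts ergodically on $\mathsf G/\Lambda$. In particular, some rung is almost surely open, so the open subgraph is connected.

Let $G$ and $G_0$ be the Green functions of the open subgraph and of $X_0$. A function which does not depend on the sheet has no gradient across the rungs. So \eqref{eq:reproduce} and exhaustion give
\begin{equation}\label{eq:sheets}
G((z,i),(y,0))+G((z,i),(y,1))=G_0(z,y).
\end{equation}
Fix a horoball $\mathcal B$ of $g\mathcal H$, with center $\xi$. The graph $X_0$ has a constant gauge, so Proposition \ref{prop:ancona} and Theorem \ref{thm:criterion} apply to it. Let $h(z)=\lim_{y\to\xi}G_0(z,y)/G_0(o,y)$, and put $\tilde h(z,i)=h(z)$. If the open subgraph were boundary regular, \eqref{eq:sheets} would identify its Martin kernel at $\xi$ with $\tilde h$. It therefore suffices to show that the harmonic function $\tilde h$ is not minimal.

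Let $\gamma$ be a geodesic ray in $X_0$ from $o$ to $\xi$. For $z\in X_0$, put $n=\lfloor\ell(z)\rfloor$ and $a=\gamma(n)$. By Lemma \ref{lem:products}(b) and Proposition \ref{prop:ancona},
\[
G_0(o,z)\le C\,G_0(o,a)G_0(a,z)\qquad\text{and}\qquad h(z)\le C\,\frac{G_0(z,a)}{G_0(o,a)}
\]
for a constant $C$. The ray $\gamma$ is a quasi-geodesic of $\bbH^d$ and stays within bounded distance of a geodesic ending at $\xi$. Hence there are $c',C'>0$ such that $d(\gamma(n),z)\ge c'n-C'$ whenever $z\notin\mathcal B$. It follows that
\[
\sum_{z\notin\mathcal B}G_0(o,z)h(z)\le C^2\sum_{n\ge0}\ \sum_{z:\,d(\gamma(n),z)\ge c'n-C'}G_0(\gamma(n),z)^2.
\]
The inner sum decays exponentially in $n$. Indeed, only paths of length at least $c'n-C'$ contribute to it, and the transition operator of $X_0$ has $\ell^2$ norm less than one. So the double sum is finite.

Consider the Doob transform by $\tilde h$ of the walk on the open subgraph. By \eqref{eq:sheets} and the last display, its mean number of visits to $(X_0\setminus\mathcal B)\times\{0,1\}$ from $(o,0)$ is finite. By irreducibility, from any starting point it crosses only finitely many rungs, and eventually stays in one sheet. Let $f(x)$ be the probability that this is the sheet $0$, for the transformed walk started at $x$. Then $f\tilde h$ is harmonic and lies between $0$ and $\tilde h$.

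If $\tilde h$ were minimal, $f$ would be constant. By the symmetry between the sheets, it would equal $1/2$. But L\'evy's zero--one law shows that $f$ converges to $0$ or $1$ along the transformed walk. So $\tilde h$ is not minimal.
\end{proof}

\appendix
\section{Auxiliary results}\label{app}

\begin{lemma}\label{lem:products}
Let $\gamma$ be a geodesic ray from $o$, define $\ell$ by \eqref{eq:ell}, and let $a=\gamma(n)$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $\ell(z)<n-\tau$ and $\ell(z')\ge n$, then $(z|z')_a\le3\tau$.
\item If $n=\lfloor\ell(z)\rfloor$, then $(z|o)_a\le\tau$, and $(z|\gamma(n'))_a\le2\tau$ for all $n'\ge n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding the definition gives
\begin{equation}\label{eq:base-change}
(z|z')_a=n+(z|z')_o-(z|a)_o-(z'|a)_o.
\end{equation}
Apply \eqref{eq:hyp} with one point tending to infinity along $\gamma$. For all sites $z,z'$, this gives
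\[
(z|a)_o\ge\min\{\ell(z),n\}-\tau\qquad\text{and}\qquad\ell(z)\ge\min\{(z|z')_o,\ell(z')\}-\tau.
\]
In case (a), it follows that $(z|z')_o\le\ell(z)+\tau$, $(z|a)_o\ge\ell(z)-\tau$ and $(z'|a)_o\ge n-\tau$. In case (b), we have $(z|a)_o\ge n-\tau$, $(z|\gamma(n'))_o\le n+1$ and $(\gamma(n')|a)_o=n$. Substitute these into \eqref{eq:base-change}.
\end{proof}

The last lemma is a form of the theorem of Babson and Benjamini \cite{BB} on cutsets in finitely presented groups. The argument is Tim\'ar's \cite{T}.

\begin{lemma}\label{lem:timar}
Suppose that every cycle in $X$ is a sum modulo $2$ of cycles of length at most $t$. Let $S_1,S_2\subset X$ satisfy $d(S_1,S_2)>t$. If two sites are joined by a path avoiding $S_1$ and by a path avoiding $S_2$, then they are joined by a path avoiding $S_1\cup S_2$.
\end{lemma}

\begin{proof}
We may assume that the two sites are distinct. Let $\gamma_i$ be a self-avoiding path between them which avoids $S_i$, and view paths as sets of edges. Write $\gamma_1+\gamma_2$ as a sum modulo $2$ of cycles of length at most $t$. Let $\Sigma_2$ be the sum of those cycles which meet $S_1$, and let $\Sigma_1$ be the sum of the others. Then $\Sigma_i$ avoids $S_i$ for $i=1,2$. The finite edge set
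\[
\gamma_1+\Sigma_1=\gamma_2+\Sigma_2
\]
therefore avoids both sets. Its only vertices of odd degree are the two given sites, so it contains a path between them.
\end{proof}

\end{document}
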